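\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\eps}{\varepsilon}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}

\title{Maker-Breaker games for Steiner systems\\ and rainbow matchings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study biased Maker-Breaker games in which Maker wants to claim a perfect matching of a given hypergraph. We prove a transference theorem for arbitrary hypergraphs: if a $p$-random set of edges is more likely than not to match a random half of the vertices, then Maker wins against every bias up to $1/(3p)$.

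The main application is to designs. For all $q>r\ge1$, the game in which Maker claims $q$-subsets of $[n]$ and wants an $(n,q,r)$-Steiner system has threshold bias $\Theta(n^{q-r}/\log n)$, as the random graph intuition predicts. To prove this, we show that a uniformly random divisible $r$-graph decomposes into cliques from a random family of density $O(\log n/n^{q-r})$. As a second application, we find the order of the threshold bias of the rainbow perfect matching game of Barkey et al., in every uniformity.
\end{abstract}

\section{Introduction}

\subsection{Designs and rainbow structures}

Many central objects of combinatorics are exact covers. An \emph{$(n,q,r)$-Steiner system} is a family of $q$-subsets of $[n]$ that covers every $r$-subset exactly once. It can exist only if $n$ is \emph{admissible}, that is, if $\binom{q-i}{r-i}$ divides $\binom{n-i}{r-i}$ for all $0\le i<r$. Keevash~\cite{Keevash} proved that this condition suffices for large $n$; further proofs are given in~\cite{GKLO,DP}. In the same way, a rainbow perfect matching in a system of $n/2$ graphs on $[n]$ covers every vertex and every color exactly once. Both objects are perfect matchings of an auxiliary hypergraph.

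A random $q$-graph is conjectured to contain an $(n,q,r)$-Steiner system once its density is a large multiple of $\log n/n^{q-r}$. For $r=1$ this is a theorem of Johansson, Kahn and Vu~\cite{JKV}. For Steiner triple systems it was proved by Jain and Pham~\cite{JP} and by Keevash~\cite{Keevash2}, following~\cite{SSS,KKKMO}. For $r=2$ and general $q$, Delcourt, Kelly and Postle~\cite{DKP} showed that density $n^{-(q-6)/2}$ suffices. The survey~\cite{Postle} lists all cases except $r=1$ and $(q,r)=(3,2)$ as open.

\subsection{Maker-Breaker games}

In a $(1:b)$ Maker-Breaker game, two players take turns claiming free elements of a finite board. Maker starts and takes one element per turn, and Breaker takes $b$. Maker wins if she ends up owning one of the given winning sets. The \emph{threshold bias} $b_{\mathcal H}$ of a game $\mathcal H$ is the least $b$ for which Breaker wins. We refer to~\cite{HKSS} for background.

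The \emph{random graph intuition}, which goes back to Chv\'atal and Erd\H{o}s~\cite{CE}, predicts that $b_{\mathcal H}$ is about $1/p$, where $p$ is the density at which a random subset of the board starts to contain a winning set. The prediction is correct for connectivity~\cite{GS} and Hamiltonicity~\cite{Kriv}. It is wrong for triangle factors, which appear at density $n^{-2/3+o(1)}$ although a bias of order $\sqrt n$ prevents every triangle~\cite{CE}. Barkey, Borchardt, Clemens, Maksimovi\'c, Mikala\v{c}ki and Stojakovi\'c~\cite{source} recently tested it on graph systems. They showed that it fails for rainbow connectivity with constantly many colors, and that it gives the right order for rainbow spanning trees. They conjectured that it is correct for rainbow perfect matchings.

Much less is known for exact covers by sets with three or more elements. For perfect matchings in the complete $q$-graph, Bennett, Frieze and Pegden~\cite{BFP} placed the threshold bias between $n/(2q\log n)$ and $O(n^{q-1}/\log n)$. Ferber, Krivelevich and Naves~\cite{FKN} derive Maker's wins from local resilience of random structures, which is a much stronger input than a threshold. Nenadov~\cite{Nenadov} transfers thresholds to Picker-Chooser games for all increasing properties. Triangle factors show that no such statement holds for all Maker-Breaker games.

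\subsection{Perfect matching games}

Our first result is a transference theorem for all exact cover problems. The \emph{perfect matching game} on a hypergraph $(V,E)$ has board $E$, and its winning sets are the partitions of $V$ into edges. For a family $W$ of non-empty sets, let $\Sigma(W)$ be the family of all sets that can be partitioned into members of $W$, including $\varnothing$. Let $E_p$ be the random subset of $E$ that contains each element independently with probability $p$.

\begin{definition}
A non-empty family $\Omega$ of subsets of $V$ is \emph{splitting} if for every $U\in\Omega$ we have $V\setminus U\in\Omega$, and $U\setminus T\in\Omega$ for every edge $T\subseteq U$.
\end{definition}

One should think of $\Omega$ as the family of all sets without a divisibility obstruction, and of a uniformly random member of $\Omega$ as a random half of $V$.

\begin{theorem}\label{thm:transfer}
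Let $(V,E)$ be a finite hypergraph with a splitting family $\Omega$. Let $U\in\Omega$ be uniformly random and independent of $E_p$, and suppose that
\[
\Pr\big[U\in\Sigma(E_p)\big]>\tfrac12 .
\]
Then Maker wins the $(1:b)$ perfect matching game on $(V,E)$ for every $b\le \frac1{3p}$.
\end{theorem}

There is no assumption on degrees, codegrees or edge sizes. Maker's strategy uses a potential in the tradition of Erd\H{o}s and Selfridge~\cite{ES}. As in~\cite{Nenadov}, it is the conditional expectation of a monotone function, and we control it through influences. The function counts the sets that Maker can partition, much as one counts subset sums in additive combinatorics~\cite{EH}. The key observation is that one new edge at most doubles the influence of any other edge.

\subsection{Steiner system game}

\begin{definition}[Steiner system game $\mathcal{S}_{n,q,r}$]
The board consists of all $q$-subsets of $[n]$. Maker wins if her sets contain an $(n,q,r)$-Steiner system.
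\end{definition}

Our main result is that the random graph intuition gives the right order for all these games.

\begin{theorem}\label{thm:steiner}
For all $q>r\ge1$ there is $c>0$ such that, for large admissible $n$,
\[
c\,\frac{n^{q-r}}{\log n}\le b_{\mathcal{S}_{n,q,r}}\le(1+o(1))\frac{\binom{n-r}{q-r}}{r\log n}.
\]
\end{theorem}

We know of no earlier result on this game for $r\ge2$, even for triple systems. For $r=1$ the theorem closes the gap left in~\cite{BFP} up to a constant factor.

To apply Theorem~\ref{thm:transfer} we need a statement about random halves. We identify an $r$-graph with its edge set. A \emph{block} is a copy of the complete $r$-graph $K_q^r$, and $\cB$ is the set of all blocks in $K_n^r$. Steiner systems are then partitions of $K_n^r$ into blocks. An $r$-graph is \emph{divisible} if, for every $0\le i<r$, the degree of every $i$-set is a multiple of $\binom{q-i}{r-i}$.

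\begin{theorem}\label{thm:half}
For all $q>r\ge1$ there is $C$ such that the following holds for $p=C\log n/n^{q-r}$. If $U$ is a uniformly random divisible $r$-graph on $[n]$, independent of $\cB_p$, then a.a.s.\ $U\in\Sigma(\cB_p)$.
\end{theorem}

The proof uses the refined absorbers of Delcourt and Postle~\cite{DP}. Exchanging the blocks of an absorber by means of randomly placed gadgets is an idea from~\cite{SSS,DKP}, where it costs a growing factor in the density. Our Lemma~\ref{lem:replace} avoids this loss by using the randomness of $U$.

The result extends to random boards.

\begin{corollary}\label{cor:random}
For all $q>r\ge1$ there is $c>0$ such that, for admissible $n$ and $1\le b\le cp_0n^{q-r}/\log n$, Maker a.a.s.\ wins the $(1:b)$ Steiner system game on the board $\cB_{p_0}$.
\end{corollary}

In particular, the case $b=1$ gives the conjectured bound $O(\log n/n^{q-r})$ on the threshold for Steiner systems.

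\subsection{Rainbow perfect matching game}

\begin{definition}[Rainbow perfect matching game $\mathcal{RP}_{n,q}$]
Let $q\ge2$ divide $n$. The board consists of $n/q$ copies of the complete $q$-graph on $[n]$. Maker wins if she claims a perfect matching with one edge from each copy.
\end{definition}

\begin{theorem}\label{thm:rainbow}
For every $q\ge2$ there is $c>0$ such that, for large $n$ divisible by $q$,
\[
c\,\frac{n^q}{\log n}\le b_{\mathcal{RP}_{n,q}}\le(1+o(1))\frac{\binom nq}{\log n}.
\]
\end{theorem}

For $q=2$, the conjecture in~\cite{source} is that the upper bound is asymptotically tight. Theorem~\ref{thm:rainbow} confirms its order of magnitude, but we do not determine the constant.

\bigskip
\textbf{Organisation of the paper.} Section~\ref{sec:prelim} lists the tools we use. In Section~\ref{sec:games} we prove Theorem~\ref{thm:transfer} and deduce the results on games, assuming Theorem~\ref{thm:half}. That theorem is proved in Section~\ref{sec:half}, with one routine lemma deferred to the appendix. Section~\ref{sec:concluding} contains open problems.

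\bigskip
\textbf{Notation.} Logarithms are natural, and a.a.s.\ means with probability tending to $1$ as $n\to\infty$. The integers $q,r$ are fixed and $n$ is large. We write $k=\binom qr$ and $D=\binom{n-r}{q-r}$, so a block has $k$ edges and an edge of $K_n^r$ lies in $D$ blocks. We write $V(G)$ for the set of vertices covered by $G$. Rounding is ignored where it does not matter.

\section{Preliminaries}\label{sec:prelim}

\subsection{Positional Game Tools}

For Breaker we only need the Box Game.

\begin{theorem}[\cite{CE}, see also~\cite{HKSS}]\label{thm:box}
Suppose that the board contains $m$ disjoint sets of free elements, each of size at most $(b-1)\log m$. Then Breaker, playing with bias $b$, can claim one of these sets completely, whoever moves first.
\end{theorem}

\subsection{Probabilistic Tools}

We use the following standard forms of the inequalities of Chernoff and Talagrand, see~\cite{AS}.

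\begin{lemma}\label{lem:conc}
\begin{enumerate}
\item[(a)] Let $Y_1,Y_2,\ldots\in[0,d]$ be a finite adapted sequence such that $\sum_i\Exp[Y_i\mid\text{past}]\le\mu$ always. Then $\Pr[\sum_iY_i\ge2\mu]\le e^{-\mu/(3d)}$.
\item[(b)] Let $f\ge0$ be an integer-valued function of independent trials with $\Exp f=O(n)$. Suppose that one trial changes $f$ by $O(1)$, and that $f\ge x$ can always be certified by $O(x)$ trials. Then $\Pr[|f-\Exp f|>n^{2/3}]\le e^{-\Omega(n^{1/3})}$.
\end{enumerate}
\end{lemma}

A random subset $M$ of $E$ is \emph{$\lambda$-spread} if $\Pr[J\subseteq M]\le\lambda^{|J|}$ for all $J\subseteq E$.

\begin{theorem}[Frankston, Kahn, Narayanan and Park~\cite{FKNP}]\label{thm:spread}
There is a constant $K$ with the following property. If $M$ is $\lambda$-spread, always has size at most $n$, and $p\ge K\lambda\log n$, then a.a.s.\ $E_p$ contains a possible value of $M$.
\end{theorem}

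\subsection{Design Tools}

For an $r$-graph $G$, let $\partial G$ be the vector that lists, for every vertex set $I$ with $|I|<r$, the degree of $I$ modulo $\binom{q-|I|}{r-|I|}$. The map $\partial$ is additive on edge-disjoint unions and vanishes on blocks. Moreover, $G$ is divisible if and only if $\partial G=0$.

A family of subsets of $[n]$, counted with multiplicity and each of size at least $r-1$, is \emph{$\theta$-bounded} if every $(r-1)$-set lies in at most $\theta n$ members. Then every set $I$ with $|I|<r$ lies in at most $\theta n^{r-|I|}$ members. We apply this notion in particular to $r$-graphs.

\begin{theorem}[Glock, K\"uhn, Lo and Osthus~\cite{GKLO}, see also~\cite{DKP2}]\label{thm:absorber}
For every divisible $r$-graph $N$ there is an $r$-graph $A'$ with no edge inside $V(N)$ such that both $A'$ and $N\cup A'$ can be partitioned into blocks.
\end{theorem}

The next result is the Refined Omni-Absorber Theorem for a complete host.

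\begin{theorem}[Delcourt and Postle~\cite{DP}]\label{thm:omni}
There is $C_0=C_0(q,r)$ such that the following holds for fixed $0<\theta\le1/C_0$ and large $n$. For every $\theta$-bounded $X\subseteq K_n^r$ there are a $C_0\theta$-bounded $A_0\subseteq K_n^r\setminus X$ and a family $\cF$ of blocks in $X\cup A_0$ such that every edge lies in at most $C_0$ members of $\cF$, and $X'\cup A_0\in\Sigma(\cF)$ for every divisible $X'\subseteq X$.
\end{theorem}

\section{Perfect matching games}\label{sec:games}

\subsection{Proof of Theorem~\ref{thm:transfer}}

\begin{proof}[Proof of Theorem~\ref{thm:transfer}]
For $W\subseteq E$ let $f(W)=|\Sigma(W)\cap\Omega|$. This function is increasing. For $z\in[0,1]^E$ let $F(z)=\Exp f(W)$, where $W$ contains each $T$ independently with probability $z_T$. Then $F$ is multilinear, and $g_T(z):=\partial F/\partial z_T$ is non-negative and multilinear. We describe a position of the game by setting $z_T=1$ for Maker's edges, $z_T=0$ for Breaker's edges and $z_T=p$ for free edges.

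\medskip
\textbf{Strategy:} Maker always claims a free edge $T$ for which $g_T(z)$ is largest.

\medskip
\textbf{Strategy discussion:} We write $W+T$ for $W\cup\{T\}$.

\begin{claim}\label{clm:double}
For every $W\subseteq E$ and distinct $T,T'\in E\setminus W$,
\[
f(W+T+T')-f(W+T)\le2\big(f(W+T')-f(W)\big).
\]
\end{claim}

\begin{proof}
Let $\mathcal N=(\Sigma(W+T')\setminus\Sigma(W))\cap\Omega$. Take $U\in\Omega$ that lies in $\Sigma(W+T+T')$ but not in $\Sigma(W+T)$, and fix a partition of $U$ into members of $W+T+T'$. If this partition does not use $T$, then $U\in\mathcal N$. If it uses $T$, then $U\setminus T$ lies in $\Omega$ and in $\Sigma(W+T')$. It does not lie in $\Sigma(W)$, since $U\notin\Sigma(W+T)$. Hence $U\setminus T\in\mathcal N$. Each of the two cases accounts for at most $|\mathcal N|$ sets $U$.
\end{proof}

\begin{claim}
No round of the game decreases $F(z)$.
\end{claim}

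\begin{proof}
Let $T\ne T'$ be free. Let $g^0$ and $g^1$ be the values of $g_{T'}$ after $z_T$ is changed to $0$ and to $1$, respectively. Then $g_{T'}(z)=(1-p)g^0+pg^1$, and averaging Claim~\ref{clm:double} gives $g^1\le2g^0$. Therefore
\[
g^1\le2g_{T'}(z)\qquad\text{and}\qquad g^0\le g_{T'}(z)/(1-p).
\]
Let $g$ be the largest derivative at a free edge at the start of the round. Maker's move increases $F$ by $(1-p)g$, and afterwards all derivatives at free edges are at most $2g$. Just before Breaker claims his $j$-th edge, they are at most $2g(1-p)^{1-j}$. So Breaker decreases $F$ by at most
\[
\sum_{j=1}^b2pg(1-p)^{1-j}=2(1-p)g\big((1-p)^{-b}-1\big)\le(1-p)g,
\]
where we used $(1-p)^b\ge1-bp\ge\frac23$.
\end{proof}

By assumption, $F(z)>|\Omega|/2$ at the start. At the end, $F(z)=f(M)$, where $M$ is Maker's set. Thus more than half of the members of $\Omega$ lie in $\Sigma(M)$. As $\Omega$ is closed under complements, there is a set $U$ such that both $U$ and $V\setminus U$ lie in $\Sigma(M)$. Hence $V\in\Sigma(M)$.
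\end{proof}

\subsection{Proofs of Theorem~\ref{thm:steiner} and Corollary~\ref{cor:random}}

\begin{proof}[Proof of Theorem~\ref{thm:steiner}]
\textbf{Upper bound:} Let $N=\binom nr$, $m=N/\log^2N$ and $b=(1+\eps)D/\log N$ with $\eps>0$ fixed. If we choose $m$ edges of $K_n^r$ at random, the expected number of blocks containing at least two of them is at most $\binom nqk^2(m/N)^2=kDm/\log^2N$. Breaker fixes a choice that meets this bound, and claims all of these blocks that Maker does not take. This needs $o(m)$ rounds.

Afterwards at least $m/2$ of the chosen edges lie in no block of Maker. The free blocks through these edges form disjoint sets of size at most $D\le(b-1)\log(m/2)$. By Theorem~\ref{thm:box}, Breaker gets all blocks through some edge and wins. Note that $\log N=(r+o(1))\log n$.

\medskip
\textbf{Lower bound:} The game is the perfect matching game with ground set $K_n^r$ and edge set $\cB$. Since $n$ is admissible, $\partial K_n^r=0$, so the divisible $r$-graphs on $[n]$ form a splitting family. By Theorems~\ref{thm:transfer} and~\ref{thm:half}, Maker wins for $b\le n^{q-r}/(3C\log n)$.
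\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:random}]
Take $C$ and $p$ from Theorem~\ref{thm:half} and let $c=1/(3C)$, so that $p/p_0\le1/(3b)$. A $(p/p_0)$-random subset of $\cB_{p_0}$ is distributed like $\cB_p$. By Markov's inequality, the board $\cB_{p_0}$ a.a.s.\ satisfies the hypothesis of Theorem~\ref{thm:transfer} with $p/p_0$ in place of $p$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rainbow}}

\begin{proof}[Proof of Theorem~\ref{thm:rainbow}]
For the upper bound, apply Theorem~\ref{thm:box} to the $n/q$ copies.

For the lower bound, let $V$ consist of $[n]$ and the $n/q$ colors, and regard a $q$-set together with its color as an edge on $V$. The sets that consist of $s$ colors and $qs$ vertices, for some $s$, form a splitting family. There are $\binom{n/q}{s}\binom n{qs}$ such sets for each $s$, so a random member $U$ a.a.s.\ has $s\ge n/(4q)$. Such a set has $(qs)!/q!^s$ perfect matchings, and a uniformly random one contains $j$ given edges with probability at most
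\[
q!^{\,j}\,\frac{(qs-qj)!}{(qs)!}\le\Big(q!\Big(\frac e{qs}\Big)^q\Big)^j .
\]
So it is $O(n^{-q})$-spread. By Theorem~\ref{thm:spread}, a.a.s.\ $U\in\Sigma(E_p)$ for some $p=O(\log n/n^q)$, and Theorem~\ref{thm:transfer} applies.
\end{proof}

\section{Decomposing a random divisible hypergraph}\label{sec:half}

For $r=1$, the set $U$ in Theorem~\ref{thm:half} has size divisible by $q$, and a.a.s.\ at least $n/4$. The theorem then follows from~\cite{JKV}. From now on let $r\ge2$, let \emph{graph} mean $r$-graph, and let $\Omega$ be the family of divisible graphs on $[n]$.

We first decompose $U$ using random blocks together with a sparse family of small divisible graphs, which we call pieces. We then withdraw the pieces one at a time, at the price of $O(\log n)$ further random blocks for each.

\subsection{Gadgets and typical graphs}

A \emph{gadget} rooted at $R\subseteq[n]$ is a graph $A$ on $R$ and $v$ new vertices in which every edge contains a new vertex. A \emph{placement} is one of the $n^v$ maps $\psi$ that fix $R$ and send the new vertices to $[n]$. It is an \emph{embedding into $G$} if it is injective and $\psi(A)\subseteq G$.

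Given a graph $L$, extend each edge to a block using $q-r$ new vertices of its own. Let $L^-$ be the union of these blocks, minus $L$. Then $\partial L^-=-\partial L$, and $V(L)\subseteq V(L^-)$ because $r\ge2$. We need two kinds of gadget.

The \emph{fake edge} for an $r$-set $e$ is $(\{e\}^-)^-$, rooted at $e$. It has the same value of $\partial$ as $\{e\}$. Such gadgets are used in~\cite{DP}. Let $h_0$ be $k$ times the number of vertices of a fake edge.

Now let $L$ be divisible. Let $A'$ be given by Theorem~\ref{thm:absorber} for $L^-$, and put $P=L\cup L^-$. The \emph{switcher} for $L$ is $A=L^-\cup A'$, rooted at $V(L)$. We fix two ordered partitions:
\begin{enumerate}
\item[(S1)] a partition of $A$ into blocks;
\item[(S2)] a partition of $A\cup L$ that starts with $P$ and continues with blocks partitioning $A'$.
\end{enumerate}
We call their members \emph{parts}. For a part $B$, let $J_B$ be the union of the parts that come after $B$ in its partition. Since $P$ comes first, $J_B$ is always a divisible subgraph of $A$.

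The \emph{template blocks} are the parts other than $P$, together with the $|L|$ blocks that make up $P$. The \emph{root} of a template block is the set of its vertices in $V(L)$. It is either an edge of $L$ or has fewer than $r$ elements. A \emph{sample for $L$} is obtained by choosing, independently for each template block, a uniformly random block of $K_n^r$ whose vertex set contains its root.

We fix one switcher for each isomorphism type of divisible graph with at most $h_0$ vertices. Let $h\ge h_0+q+r$ be a constant that bounds their numbers of vertices, parts and template blocks.

\begin{definition}
A graph $G$ on $[n]$ is \emph{$(\rho,\xi)$-typical} if the following holds for every $S\subseteq[n]$ with $|S|\le h$ and every family $\cI$ of $(r-1)$-subsets of $S$. The number of $z\notin S$ such that $I\cup\{z\}\in G$ for all $I\in\cI$ is $(1\pm\xi)\rho^{|\cI|}n$.
\end{definition}

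Deleting a $\theta$-bounded graph changes each of these numbers by at most $2^h\theta n$. Placing new vertices one at a time shows that a gadget with at most $h$ vertices, $v$ of them new, has at least
\begin{equation}\label{eq:count}
\big(\rho^{2^h}/2\big)^h\,n^v
\end{equation}
embeddings into any $(\rho,\frac12)$-typical graph.

\begin{lemma}\label{lem:typical}
For fixed $\xi>0$, a uniformly random $U\in\Omega$ is $(\frac12,\xi)$-typical with probability $1-e^{-\Omega(n)}$.
\end{lemma}

\begin{proof}
Let $S'\subseteq[n]$ with $|S'|\le2n/3$. We show that every graph on $S'$ occurs as $U[S']$ with the same probability, up to a factor $1+o(1)$. This suffices: given $S$ and $\cI$, split $[n]\setminus S$ into two halves and apply Chernoff's inequality to $S$ together with each half.

Let $\Gamma$ be the finite abelian group generated by the vectors $\partial\{e\}$, $e\in K_n^r$. Its exponent divides $a=\prod_{i<r}\binom{q-i}{r-i}$. Let $G$ be a uniformly random set of edges not contained in $S'$. It is enough to show that $\Pr[\partial G=x]=(1+o(1))/|\Gamma|$ for all $x\in\Gamma$. For a character $\chi$ of $\Gamma$, call an edge $e$ \emph{active} if $\chi(\partial\{e\})\ne1$. Each active edge not contained in $S'$ contributes a factor $|1+\chi(\partial\{e\})|/2\le e^{-c}$ to $|\Exp\chi(\partial G)|$, where $c=c(a)>0$.

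Choose $s=\lfloor n/(3q)\rfloor$ disjoint $(q-r)$-sets $S_1,\ldots,S_s$ outside $S'$, and let $E_j$ be the set of edges that meet $S_j$. If $e\notin E_j$, then all other edges of the block on $e\cup S_j$ lie in $E_j$. Hence every character is determined by its values on $E_j$.

For $\chi\ne1$, let $u\ge1$ be the least number of active edges in any $E_j$. At most $s(an^r)^u$ characters have a given value of $u$ (this count is in the spirit of the bound on small cuts in~\cite{KS}). Every edge lies in at most $r$ of the sets $E_j$, so each of these characters has at least $us/r$ active edges not contained in $S'$. Thus
\[
\sum_{\chi\ne1}|\Exp\chi(\partial G)|\le\sum_{u\ge1}s(an^r)^ue^{-cus/r}=o(1),
\]
and Fourier inversion completes the proof.
\end{proof}

The next lemma keeps randomly placed gadgets sparse.

\begin{lemma}\label{lem:bounded}
Fix $\theta,\kappa,d>0$, and let $(R_j)$ be a $\theta$-bounded family. Consider a random process in which each index $j$ is assigned in advance to one step, with at most $d$ indices per step. Step $i$ outputs a list of at most $\log^2n$ tuples from $[n]^{v_i}$, where $v_i\le h$. Suppose that, given the past, every tuple occurs at most $\kappa n^{-v_i}$ times in expectation. For each $j$ and each tuple output at its step, form the union of $R_j$ with the entries of the tuple. Then a.a.s.\ the family of all these unions is $2\kappa(1+h)^{r-1}\theta$-bounded.
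\end{lemma}

\begin{proof}
Fix an $(r-1)$-set $I$. Given the past, the index $j$ produces at most $\kappa(h/n)^{|I\setminus R_j|}$ unions containing $I$ in expectation. Grouping the indices by $I_0=I\cap R_j$, the sum of these bounds is at most
\[
\sum_{I_0\subseteq I}\theta n^{r-|I_0|}\,\kappa\,(h/n)^{r-1-|I_0|}=\kappa(1+h)^{r-1}\theta n .
\]
One step produces at most $d\log^2n$ unions. Apply Lemma~\ref{lem:conc}(a) and a union bound over $I$.
\end{proof}

The bulk of $U$ is handled by the following lemma, which is proved in Appendix~\ref{sec:appendix}.

\begin{lemma}\label{lem:pack}
There is $0<\xi_0\le\frac14$ such that for every $\sigma>0$ there is $C'$ with the following property. Let $H$ and $X$ be edge-disjoint graphs, where $H$ is $(\frac12,\xi_0)$-typical and $X$ is $(\sigma,\frac14)$-typical. If $p'=C'\log n/n^{q-r}$, then a.a.s.\ $\cB_{p'}$ contains edge-disjoint blocks in $H\cup X$ that cover $H$.
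\end{lemma}

\subsection{Replacing a piece by random blocks}

A \emph{cell with frozen graph $Z$} is a non-empty family of the form $\{G\in\Omega: G\cap Z=Z'\}$. The following lemma is the main step of the proof.

\begin{lemma}\label{lem:replace}
Let $L\subseteq K_n^r$ be divisible with at most $h_0$ vertices, and let its switcher $A$ have $v$ new vertices. Let $G$ be uniformly random in a cell $\cQ$ with frozen graph $Z$. Let $\phi$ be a random variable that is either an embedding of $A$ into $G\setminus Z$ or the symbol $\bot$. Suppose that, for some $\kappa\ge1$,
\[
\Pr[\phi=\psi\mid G]\le\kappa n^{-v}\qquad\text{for every placement }\psi .
\]
Let $W$ be a fixed family of graphs, and let $W'$ be the union of $t$ independent samples for $L$, independent of $G$. Then
\[
\Pr\big[G\in\Sigma(W\cup W')\big]\ge\Pr\big[\phi\ne\bot\text{ and }G\setminus\phi(A)\in\Sigma(W\cup\{L\})\big]-e^{-t/(\kappa h)}.
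\]
\end{lemma}

\begin{proof}
Let $1-\alpha$ be the probability on the right. Fix any family $W^*\supseteq W$, and put $\cS=\Sigma(W^*)$ and $\beta=\Pr[G\notin\cS]$. We show that adding one sample to $W^*$ decreases $\beta$ by at least $(\beta-\alpha)/(\kappa h)$ in expectation. Starting from $W^*=W$ and repeating this $t$ times then gives $\Exp\beta-\alpha\le(1-1/(\kappa h))^t$, as required.

For a graph $H$ let
\[
g(H)=\frac1{|\cQ|}\,\big|\{G'\in\cQ:\ G'\notin\cS,\ H\subseteq G',\ G'\setminus H\in\cS\}\big| .
\]
If the sample contains blocks that partition $H$, then adding it decreases $\beta$ by at least $g(H)$.

With probability at least $\beta-\alpha$, we have $G\notin\cS$, $\phi\ne\bot$ and $G\setminus\phi(A)\in\Sigma(W\cup\{L\})$. Suppose that this happens. Then either $G\setminus\phi(A)\in\cS$, or $L\subseteq G$ and $G\setminus(\phi(A)\cup L)\in\cS$. Rebuild $G$ from this member of $\cS$ by adding the images of the parts in order, using (S1) in the first case and (S2) in the second. Some addition leads from $\cS$ to its complement. So there is a part $B$ such that $G'=G\setminus\phi(J_B)$ satisfies
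\[
G'\notin\cS,\qquad\phi(B)\subseteq G',\qquad G'\setminus\phi(B)\in\cS .
\]
The graph $\phi(J_B)$ is divisible and disjoint from $Z$, so $G'\in\cQ$. For fixed $B$ and fixed $\phi=\psi$, the graph $G'$ determines $G$. Therefore
\begin{equation}\label{eq:parts}
\beta-\alpha\le\kappa\sum_B\ n^{-v}\sum_{\psi\text{ injective}}g(\psi(B)).
\end{equation}

Consider a template block whose root has size $i$. The proportion of placements that map it to a given block is at most $(q-i)!/n^{q-i}\le1/\binom{n-i}{q-i}$. The last quantity is the probability that the sample chooses that block for it. The template blocks in $P$ have disjoint sets of new vertices, so the same comparison holds jointly for them. Hence, for each part $B$, the expression $n^{-v}\sum_\psi g(\psi(B))$ is at most the expected decrease of $\beta$. There are at most $h$ parts, so \eqref{eq:parts} proves the assertion.
\end{proof}

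\subsection{Proof of Theorem~\ref{thm:half}}

\begin{proof}[Proof of Theorem~\ref{thm:half}]
Take $\xi_0$ from Lemma~\ref{lem:pack}, and call $U$ \emph{good} if it is $(\frac12,\xi_0/2)$-typical. Choose $0<\delta<1$ so small that deleting a $2\delta$-bounded graph from a good graph leaves a $(\frac12,\xi_0)$-typical graph. By~\eqref{eq:count} there is $\kappa=\kappa(q,r)\ge1$ such that, for each of our gadgets, a random placement is an embedding into such a graph with probability at least $1/\kappa$. Finally, let $\sigma>0$ be sufficiently small in terms of $q$, $r$, $\delta$ and $\kappa$.

\medskip
\textbf{Exploration:} We reveal a small part of $U$. At any time, $Z$ denotes the graph of all $r$-sets whose membership in $U$ has been revealed. Initially $Z=X_0$, where $X_0$ contains each $r$-set independently with probability $\sigma$. We abort if $X_0$ is not $2\sigma$-bounded, and otherwise put $X=U\cap X_0$.

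A \emph{search} for a gadget $A$ works as follows. If $Z$ is not $\delta$-bounded, we abort. Otherwise we make up to $\log^2n$ attempts. In an attempt we draw a uniformly random placement $\psi$. If $\psi$ is injective and $\psi(A)\cap Z=\varnothing$, we reveal the edges of $\psi(A)$ and add them to $Z$. If moreover they all lie in $U$, the search stops and returns $\psi$. If no attempt succeeds, we abort. Note that all graphs found by searches are pairwise edge-disjoint and disjoint from $X$.

\smallskip
\underline{Stage 1:} Apply Theorem~\ref{thm:omni} to $X$ with $\theta=2\sigma$, obtaining $A_0$ and $\cF$. The edges of $A_0$ need not lie in $U$, so we replace them by fake edges. Color $A_0$ greedily with at most $C_0k+1$ colors so that edges in a common member of $\cF$ have different colors. One color class after the other, search for a fake edge for each $e\in A_0$, and call the graph found $F_e$. Put $F_x=\{x\}$ for $x\in X$, and let
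\[
F=\bigcup_{e\in A_0}F_e,\qquad L_Q=\bigcup_{e\in Q}F_e\quad\text{for }Q\in\cF .
\]
The graphs $L_Q$ are our \emph{pieces}; list them as $L_1,\ldots,L_m$. Each piece is divisible and has at most $h_0$ vertices, and every edge lies in at most $C_0$ pieces. Since $A_0\in\Sigma(\cF)$, we have $\partial F=\partial A_0=0$. Theorem~\ref{thm:omni} therefore gives
\begin{equation}\label{eq:absorb}
X'\cup F\in\Sigma(\{L_1,\ldots,L_m\})\qquad\text{whenever }X'\subseteq X\text{ and }X'\cup F\text{ is divisible.}
\end{equation}
We abort if the family $(V(L_i))$ is not $1$-bounded. Otherwise $m\le n^r$.

\smallskip
\underline{Stage 2:} Let $G_0=U$. For $i=1,\ldots,m$, search for the switcher $A_i$ of $L_i$. If the search returns $\phi_i$, put $G_i=G_{i-1}\setminus\phi_i(A_i)$.

\medskip
\textbf{Analysis:} All decisions depend only on the revealed edges and on random choices independent of $U$. So, given the history, $U$ is uniformly distributed in a cell with frozen graph $Z$. The same is true of the current graph $G_i$, which arises from $U$ by deleting a known divisible subgraph of $Z$.

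Now condition on a good $U$. While a search makes its attempts, $Z$ is $2\delta$-bounded, so each attempt succeeds with probability at least $1/\kappa$. The expected number of attempts is thus at most $\kappa$. Hence, given $U$ and the past,
\begin{equation}\label{eq:flat}
\text{a search draws each placement at most $\kappa n^{-v}$ times in expectation.}
\end{equation}

\begin{claim}\label{clm:noabort}
A.a.s.\ the exploration does not abort, and at its end $Z$ is $\delta$-bounded.
\end{claim}

\begin{proof}
A.a.s.\ $U$ is good and $X_0$ is $2\sigma$-bounded, and we condition on such $U$ and $X_0$. There are $O(n^r)$ searches, and each runs out of attempts with probability $n^{-\omega(1)}$. So a.a.s.\ none does. By~\eqref{eq:flat} we may apply Lemma~\ref{lem:bounded} to the lists of placements drawn, taking all lists after an abort to be empty. The implicit constants below do not depend on $\sigma$.

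The root sets in Stage~1 are the edges of $A_0$, which form an $O(\sigma)$-bounded family. So a.a.s.\ the edges revealed in Stage~1 form an $O(\sigma)$-bounded graph.

Next, the family $(V(Q))_{Q\in\cF}$ is $O(\sigma)$-bounded, because $X\cup A_0$ is, and every edge lies in at most $C_0$ members of $\cF$. Whenever a fake edge for some $e\in Q$ is found, add its vertices to the set belonging to $Q$. Within one color class, each set is extended by at most one search, and each search extends at most $C_0$ sets. We apply Lemma~\ref{lem:bounded} once for each of the constantly many classes. It follows that the final family $(V(L_i))$ is a.a.s.\ $O(\sigma)$-bounded.

These are the root sets in Stage~2, so one more application shows that the edges revealed there a.a.s.\ form an $O(\sigma)$-bounded graph. As $\sigma$ is small, none of the boundedness conditions causes an abort, and the final graph $Z$ is $\delta$-bounded.
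\end{proof}

Let $W_0$ be an independent copy of $\cB_{p'}$, where $p'$ is given by Lemma~\ref{lem:pack} for $\sigma/2$. Put $t=2r\kappa h\log n$. Once Stage~1 is complete, let $W_i$ be the union of $t$ samples for $L_i$, for each $i\in[m]$. These samples are independent of everything else, given the history of Stage~1. For $0\le i\le m$, let $\cE_i$ be the event that Stage~1 and the first $i$ searches of Stage~2 are completed, and that
\[
G_i\in\Sigma\big(W_0\cup\{L_1,\ldots,L_i\}\cup W_{i+1}\cup\dots\cup W_m\big).
\]

\begin{claim}
A.a.s.\ $\cE_m$ holds.
\end{claim}

\begin{proof}
By Lemma~\ref{lem:typical}, Claim~\ref{clm:noabort} and Chernoff's inequality, a.a.s.\ the exploration is completed, $U$ is good, $Z$ is $\delta$-bounded, and $X$ is $(\sigma/2,\frac14)$-typical. We have $X\cup F\subseteq G_m$. The graph $H=G_m\setminus(X\cup F)$ arises from $U$ by deleting a subgraph of $Z$, so it is $(\frac12,\xi_0)$-typical. By Lemma~\ref{lem:pack}, a.a.s.\ $W_0$ contains edge-disjoint blocks in $H\cup X$ that cover $H$. Deleting them from $G_m$ leaves a divisible graph $X'\cup F$ with $X'\subseteq X$. Now apply~\eqref{eq:absorb}.
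\end{proof}

\begin{claim}
A.a.s.\ $\cE_0$ holds.
\end{claim}

\begin{proof}
Fix the history of a completed Stage~1, and write $\Pr'$ for the conditional probability. Let $i\in[m]$. Condition further on the history of the first $i-1$ searches of Stage~2, assuming that they succeeded, and on $W_0,W_{i+1},\ldots,W_m$. Then $G_{i-1}$ is uniform in a cell, determines $U$, and is independent of $W_i$.

Let $\phi=\phi_i$ if $U$ is good and the $i$-th search succeeds, and let $\phi=\bot$ otherwise. By~\eqref{eq:flat}, Lemma~\ref{lem:replace} applies with $G=G_{i-1}$, $L=L_i$, $W'=W_i$ and
\[
W=W_0\cup\{L_1,\ldots,L_{i-1}\}\cup W_{i+1}\cup\dots\cup W_m .
\]
Averaging over the extra conditioning gives
\[
{\Pr}'[\cE_{i-1}]\ge{\Pr}'[\cE_i]-{\Pr}'[U\text{ is not good}]-n^{-2r}.
\]
We sum over $i$, use $m\le n^r$, and average over Stage~1. By Lemma~\ref{lem:typical},
\[
\Pr[\cE_0]\ge\Pr[\cE_m]-n^r\big(e^{-\Omega(n)}+n^{-2r}\big)=1-o(1).\qedhere
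\]
\end{proof}

So a.a.s.\ $U\in\Sigma(W_0\cup W_1\cup\dots\cup W_m)$, and it remains to fit these blocks into $\cB_p$. A set $I$ with $|I|<r$ lies in at most $n^{r-|I|}$ of the sets $V(L_i)$, and an edge lies in at most $C_0$ pieces. Hence, for each $I$ with $|I|\le r$, the samples require at most $C_1n^{r-|I|}\log n$ independent uniformly random blocks through $I$, where $C_1$ is a large constant.

For each such $I$, take an infinite sequence of independent uniformly random blocks through $I$, and let the samples use its terms in order. Truncate the sequences at independent Poisson lengths with means $2C_1n^{r-|I|}\log n$. A.a.s.\ every truncated sequence contains all the terms that were used. In the union of the truncated sequences, the blocks $T$ appear independently, each with probability at most
\[
\sum_{I\subseteq V(T),\ |I|\le r}\frac{2C_1n^{r-|I|}\log n}{\binom{n-|I|}{q-|I|}}=O\Big(\frac{\log n}{n^{q-r}}\Big).
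\]
This union is independent of $U$ and $W_0$. So for large $C$, its union with $W_0$ can be coupled to lie in a copy of $\cB_p$ that is independent of $U$. This proves the theorem.
\end{proof}

\section{Concluding remarks}\label{sec:concluding}

\subsection{Optimality of our results}

Theorems~\ref{thm:steiner} and~\ref{thm:rainbow} leave a constant factor open. Some loss is inherent in Theorem~\ref{thm:transfer}, because an element of a random half keeps only about a $2^{1-k}$ fraction of its blocks. We expect that Breaker's best plan is to isolate a single $r$-set.

\begin{conjecture}
For all $q>r\ge1$ and admissible $n$, we have $b_{\mathcal S_{n,q,r}}=(1+o(1))\binom{n-r}{q-r}/(r\log n)$.
\end{conjecture}

\subsection{More structures}

Theorem~\ref{thm:transfer} reduces any exact cover game to a question about random halves. For Latin squares, what is missing is a tripartite version of Theorem~\ref{thm:half}.

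\begin{problem}
Maker and Breaker claim edges of $n$ copies of $K_{n,n}$. Maker wants a partition of $K_{n,n}$ into $n$ perfect matchings, one from each copy. Is the threshold bias of order $n/\log n$?
\end{problem}

Our method does not cover the rainbow Hamiltonicity game of~\cite{source}, since connectivity is not an exact cover constraint. In that game and in the rainbow spanning tree game, the colors are disjoint boxes of size $\binom n2$. By Theorem~\ref{thm:box}, Breaker wins both with bias $(\frac12+o(1))n^2/\log n$. So the leading constant $1$ conjectured for them in~\cite{source} should be replaced by one that is at most $\frac12$.

\begin{thebibliography}{99}
\small
\bibitem{AS} N. Alon and J. H. Spencer, \emph{The probabilistic method}, 4th ed., Wiley, 2016.
\bibitem{source} J. Barkey, B. Borchardt, D. Clemens, M. Maksimovi\'c, M. Mikala\v{c}ki and M. Stojakovi\'c, \emph{Rainbow connectivity Maker-Breaker game}, arXiv:2603.09770.
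\bibitem{BFP} P. Bennett, A. Frieze and W. Pegden, \emph{Some Maker-Breaker games on hypergraphs}, arXiv:2509.02788.
\bibitem{CE} V. Chv\'atal and P. Erd\H{o}s, \emph{Biased positional games}, Ann. Discrete Math. 2 (1978), 221--229.
\bibitem{DKP} M. Delcourt, T. Kelly and L. Postle, \emph{Thresholds for $(n,q,2)$-Steiner systems via refined absorption}, arXiv:2402.17858.
\bibitem{DKP2} M. Delcourt, T. Kelly and L. Postle, \emph{A short proof of the existence of $K_q^r$-absorbers}, arXiv:2412.09710.
\bibitem{DP} M. Delcourt and L. Postle, \emph{Refined absorption: a new proof of the existence conjecture}, arXiv:2402.17855.
\bibitem{EH} P. Erd\H{o}s and H. Heilbronn, \emph{On the addition of residue classes mod $p$}, Acta Arith. 9 (1964), 149--159.
\bibitem{ES} P. Erd\H{o}s and J. L. Selfridge, \emph{On a combinatorial game}, J. Combin. Theory Ser. A 14 (1973), 298--301.
\bibitem{FKN} A. Ferber, M. Krivelevich and H. Naves, \emph{Generating random graphs in biased Maker-Breaker games}, Random Structures Algorithms 47 (2015), 615--634.
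\bibitem{FKNP} K. Frankston, J. Kahn, B. Narayanan and J. Park, \emph{Thresholds versus fractional expectation-thresholds}, Ann. of Math. 194 (2021), 475--495.
\bibitem{GS} H. Gebauer and T. Szab\'o, \emph{Asymptotic random graph intuition for the biased connectivity game}, Random Structures Algorithms 35 (2009), 431--443.
\bibitem{GKLO} S. Glock, D. K\"uhn, A. Lo and D. Osthus, \emph{The existence of designs via iterative absorption: hypergraph $F$-designs for arbitrary $F$}, Mem. Amer. Math. Soc. 284 (2023).
\bibitem{Gottlieb} D. H. Gottlieb, \emph{A certain class of incidence matrices}, Proc. Amer. Math. Soc. 17 (1966), 1233--1237.
\bibitem{HKSS} D. Hefetz, M. Krivelevich, M. Stojakovi\'c and T. Szab\'o, \emph{Positional games}, Birkh\"auser, 2014.
\bibitem{JP} V. Jain and H. T. Pham, \emph{Optimal thresholds for Latin squares, Steiner triple systems, and edge colorings}, arXiv:2212.06109.
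\bibitem{JKV} A. Johansson, J. Kahn and V. Vu, \emph{Factors in random graphs}, Random Structures Algorithms 33 (2008), 1--28.
\bibitem{KKKMO} D. Y. Kang, T. Kelly, D. K\"uhn, A. Methuku and D. Osthus, \emph{Thresholds for Latin squares and Steiner triple systems: bounds within a logarithmic factor}, arXiv:2206.14472.
\bibitem{KS} D. R. Karger and C. Stein, \emph{A new approach to the minimum cut problem}, J. ACM 43 (1996), 601--640.
\bibitem{Keevash} P. Keevash, \emph{The existence of designs}, arXiv:1401.3665.
\bibitem{Keevash2} P. Keevash, \emph{The optimal edge-colouring threshold}, arXiv:2212.04397.
\bibitem{Kriv} M. Krivelevich, \emph{The critical bias for the Hamiltonicity game is $(1+o(1))n/\ln n$}, J. Amer. Math. Soc. 24 (2011), 125--131.
\bibitem{Nenadov} R. Nenadov, \emph{Probabilistic and game thresholds}, arXiv:2610.30730.
\bibitem{Postle} L. Postle, \emph{Refined absorption: a new proof of the existence conjecture and its applications to extremal and probabilistic design theory}, arXiv:2510.19978.
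\bibitem{Rodl} V. R\"odl, \emph{On a packing and covering problem}, European J. Combin. 6 (1985), 69--78.
\bibitem{SSS} A. Sah, M. Sawhney and M. Simkin, \emph{Threshold for Steiner triple systems}, arXiv:2204.03964.
\end{thebibliography}

\appendix
\section{Packing random blocks}\label{sec:appendix}

\begin{proof}[Proof of Lemma~\ref{lem:pack}]
We combine the regularity boosting of~\cite{GKLO} with R\"odl's nibble~\cite{Rodl} and a greedy cover.

\begin{claim}\label{clm:frac}
There is $\xi_0=\xi_0(q,r)>0$ such that the following holds for every fixed $\rho>0$. The blocks of any $(\rho,2\xi_0)$-typical graph $G$ can be given weights $0\le w(T)\le2/(\rho^{k-1}D)$ with $\sum_{T\ni e}w(T)=1$ for all $e\in G$.
\end{claim}

\begin{proof}
The implicit constants in this proof depend only on $q$ and $r$. The inclusion matrix of $r$-subsets against $q$-subsets of a $(q+r)$-set is invertible~\cite{Gottlieb}. So for every copy $K$ of $K^r_{q+r}$ and every $e\in K$ there are weights $a_{K,e}(T)=O(1)$ on the blocks of $K$ whose sum is $1$ at $e$ and $0$ at every other edge.

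Let $w_0=1/(\rho^{k-1}D)$, and let $d(e)$ be $1$ minus $w_0$ times the number of blocks of $G$ through $e$. By typicality, $d(e)=O(\xi_0)$. Let $\mathcal K_e$ be the set of copies of $K_{q+r}^r$ in $G$ through $e$, and put
\[
w(T)=w_0+\sum_{e\in G}\frac{d(e)}{|\mathcal K_e|}\sum_{K\in\mathcal K_e,\ K\supseteq T}a_{K,e}(T).
\]
These weights sum to $1$ at every edge. With $k'=\binom{q+r}r$, we have $|\mathcal K_e|=\Theta(\rho^{k'-1}n^q)$, and each block lies in $O(\rho^{k'-k}n^r)$ copies of $K^r_{q+r}$ in $G$. Hence $|w(T)-w_0|=O(\xi_0)w_0$, which is at most $w_0$ if $\xi_0$ is small.
\end{proof}

\begin{claim}\label{clm:nibble}
For every fixed $\eps>0$, a.a.s.\ $\cB_{p'/2}$ contains edge-disjoint blocks in $H$ that leave an $\eps$-bounded graph uncovered.
\end{claim}

\begin{proof}
Fix a small $\eta>0$ and start with $G=H$ and $\rho=\frac12$. In one round, $G$ is $(\rho,\xi_0+o(1))$-typical. Take $w$ from Claim~\ref{clm:frac} and choose each block $T$ of $G$ independently with probability $1-e^{-\eta w(T)}$. Delete from $G$ all edges of chosen blocks. Keep the chosen blocks that share no edge with another chosen block, and call the other chosen blocks \emph{wasted}.

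Consider $S$ and $\cI$ as in the definition of typicality, and a vertex $z$ counted for them. Two distinct edges lie in common blocks of total weight $O(1/n)$. So the edges $I\cup\{z\}$, $I\in\cI$, all survive with probability $e^{-\eta|\cI|}+O(1/n)$. One block changes the number of lost vertices $z$ by at most $q$, and each loss is certified by one block. By Lemma~\ref{lem:conc}(b), the new graph is a.a.s.\ $(\rho e^{-\eta},\xi_0+o(1))$-typical.

For an $(r-1)$-set $I$, the blocks through $I$ have total weight at most $2\rho n$. So the expected number of wasted blocks through $I$ is at most $2k\eta^2\rho n$. Adding one chosen block changes this number by at most $k+1$, since the kept blocks are edge-disjoint. Each wasted block is certified by two blocks. By Lemma~\ref{lem:conc}(b), the edges of wasted blocks a.a.s.\ form a $3kq\eta^2\rho$-bounded graph.

We stop after constantly many rounds, once $2\rho\le\eps/2$. The remaining graph is then $\eps/2$-bounded. Summing a geometric series shows that the edges of all wasted blocks form a $3kq\eta$-bounded graph, and $3kq\eta\le\eps/2$ for small $\eta$. Each round chooses blocks with probability $O(n^{r-q})$, so all rounds can be coupled to use blocks of $\cB_{p'/2}$.
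\end{proof}

Choose $\delta'=\delta'(\sigma)>0$ such that deleting a $\delta'$-bounded graph from $X$ leaves a $(\sigma,\frac12)$-typical graph. Let $\eps$ be sufficiently small in terms of $\sigma$, and let $Y$ be the graph left uncovered in Claim~\ref{clm:nibble}. We cover the edges $y\in Y$ one at a time, using an independent copy of $\cB_{p'/2}$. We stop if the used part of $X$ ceases to be $\delta'$-bounded.

Call a block through $y$ a \emph{candidate} if all its other edges are unused edges of $X$. By~\eqref{eq:count} there are at least $\gamma n^{q-r}$ candidates, where $\gamma=\gamma(\sigma)>0$. They contain no other edge of $Y$, so they have not been examined before. For large $C'$, one of them is present with probability at least $1-n^{-2r}$. We choose a present candidate uniformly at random. By symmetry, any given block is chosen with probability at most $1/(\gamma n^{q-r})$.

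By Lemma~\ref{lem:bounded}, the used part of $X$ is a.a.s.\ $O(\eps/\gamma)$-bounded, and hence $\delta'$-bounded. So a.a.s.\ the process covers all of $Y$. The union of the two copies of $\cB_{p'/2}$ can be coupled to lie in $\cB_{p'}$, which proves the lemma.
\end{proof}

\end{document}
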